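\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathbb B}
\newcommand{\LL}{\mathbb L}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\hh}{\mathbf h}
\newcommand{\eps}{\varepsilon}
\newcommand{\db}{\delta_\partial}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title{Prescribed closed blow-up sets for the parabolic-elliptic\\ Keller-Segel system in dimensions $n\ge 4$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

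\begin{abstract}\noindent
We ask which sets can be blow-up sets of the parabolic-elliptic Keller-Segel system. In the plane the blow-up set is always finite, and the higher-dimensional examples described so far blow up on finitely many points or circles. We prove that, for $n\ge4$, \emph{every} nonempty closed subset $K$ of the unit $(n-3)$-sphere is the exact blow-up set of a smooth positive solution of the Neumann problem, in a $C^\infty$ strictly convex domain arbitrarily close to a ball. Thus a solution of arbitrarily small mass can blow up at infinitely many isolated points, or on a Cantor set of any dimension in $[0,n-3]$. Blow-up is of type~I, and in the original variables
$$u=(1+o(1))\,\frac{4(d^2+6\Theta)}{(d^2+2\Theta)^2},\qquad \Theta=T-t+g,$$
near $K\times\{T\}$, where $d$ is the distance to the sphere and $g\ge0$ is a function on the sphere with zero set $K$. The proof uses the shape of the boundary as a time-independent control which cancels infinitely many unstable modes.
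\end{abstract}

\section{Introduction}

Let $\Omega\subset\R^n$ be a bounded domain of class $C^\infty$. We study the parabolic-elliptic Keller-Segel system with Neumann conditions
\begin{equation}\label{KS}
\left\{\begin{array}{ll}
u_t=\Delta u-\nabla\cdot(u\nabla v)&\hbox{in }\Omega\times(0,T),\\[1mm]
0=\Delta v-v+u&\hbox{in }\Omega\times(0,T),\\[1mm]
\partial_\nu u=\partial_\nu v=0&\hbox{on }\partial\Omega\times(0,T),\\[1mm]
u(\cdot,0)=u_0&\hbox{in }\Omega,
\end{array}\right.
\end{equation}
where $0\le u_0\in C^\infty(\overline\Omega)$. Here $u$ is the density of a cell population and $v$ is the concentration of the attractant that it produces; see \cite{KS,Nagai,Horst}.

The problem has a unique maximal classical solution, and its mass is conserved. If the existence time $T$ is finite, then $u$ becomes unbounded. The places where the cells aggregate form the blow-up set
$$B(u_0)=\bigl\{p\in\overline\Omega;\ u(p_j,t_j)\to\infty\hbox{ for some sequence }(p_j,t_j)\to(p,T)\bigr\},$$
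which is nonempty and compact. Blow-up is of type I when $(T-t)\|u(t)\|_\infty$ stays bounded.

For $n=2$, Senba and Suzuki \cite{SS} proved that $B(u_0)$ is always finite. For $n\ge3$, most results concern versions of \eqref{KS} without the lower order term $-v$. Radially decreasing solutions of finite mass blow up only at the origin, and their behavior has been described with increasing precision in \cite{GMS,SW,BZ,CS}. In particular, Chabi and Souplet \cite{CS} showed for $3\le n\le9$ that such a solution is equivalent to a backward self-similar solution near the singular point in space-time, and not only inside backward parabolas. The imploding shells of \cite{CGMN} and the nonradial solutions of \cite{LZ,CNNZ} also blow up at one point. The axisymmetric solutions of \cite{HNS,BDPM} blow up on finitely many coaxial circles in $\R^3$.

To our knowledge, every finite-mass example described so far has a blow-up set which is finite modulo rotational symmetry. This leaves open whether the planar finiteness theorem has a counterpart in higher dimensions, for instance whether $B(u_0)$ must have finitely many components or an integer dimension. We show that both statements fail for $n\ge4$, even for type I blow-up in smooth convex domains.

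Our building block is the explicit three-dimensional self-similar solution of Brenner et al.~\cite{BCKSV}. For $x\in\R^3$ and $\theta=T-t$, it reads
\begin{equation}\label{UV}
U(x,\theta)=\frac4S+\frac{16\theta}{S^2}=\frac{4(|x|^2+6\theta)}{(|x|^2+2\theta)^2},\qquad V(x,\theta)=-2\log S,\qquad S=|x|^2+2\theta .
\end{equation}
It is stable in $\R^3$ under radial \cite{GS,CZ} and nonradial \cite{LZ} perturbations.

\section{Main results}

\subsection{Prescribed blow-up set and macroscopic behavior}

Write $p=(p',p'')\in\R^2\times\R^{n-2}$ and consider the $(n-3)$-sphere
$$\Sigma=\{p\in\R^n;\ p'=0,\ |p''|=1\}\subset\mathbb S^{n-1}.$$
For $p$ near $\Sigma$, let $d(p)$ be its distance to $\Sigma$ and let $z(p)$ be the nearest point of $\Sigma$. For a small function $h$ on $\mathbb S^{n-1}$, put
$$\Omega_h=\{s\omega;\ \omega\in\mathbb S^{n-1},\ 0\le s<1-h(\omega)\}.$$

\begin{theo}\label{main}
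Let $n\ge4$, let $K\subset\Sigma$ be nonempty and closed, and let $j\in\mathbb N$, $\eps>0$. There exist $h\in C^\infty(\mathbb S^{n-1})$, vanishing to infinite order on $\Sigma$, and a positive $u_0\in C^\infty(\overline{\Omega_h})$, with
$$\|h\|_{C^j}<\eps,\qquad \int_{\Omega_h}u_0<\eps,$$
such that the solution of \eqref{KS} in $\Omega_h$ blows up at a finite time $T$ and has the following properties.
\begin{itemize}
\item[(i)] (Blow-up set) $B(u_0)=K$.
\item[(ii)] (Type I rate) $\lim_{t\to T}(T-t)\|u(t)\|_\infty=6$.
\item[(iii)] (Macroscopic behavior) There exist $\sigma>0$ and $0\le g\in C^\infty(\Sigma)$ with $g^{-1}(0)=K$ such that, for $p\in\overline{\Omega_h}$ near $\Sigma$ and $0\le t<T$,
\begin{equation}\label{macro}
u(p,t)=\Bigl(1+O\bigl((d^2+\Theta)^{\sigma/2}\bigr)\Bigr)\frac{4(d^2+6\Theta)}{(d^2+2\Theta)^2},\qquad d=d(p),\quad \Theta=T-t+g(z(p)).
\end{equation}
\end{itemize}
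\end{theo}

The domain is strictly convex when $j\ge2$ and $\eps$ is small. Letting $t\to T$ in \eqref{macro} gives the final profile outside $K$.

Formula \eqref{macro} has the same form as the macroscopic description of stable radial blow-up in $\R^3$ obtained in \cite{CS}. Each three-dimensional section normal to $\Sigma$ follows that scenario with its own blow-up time $T+g(z)$, and the set where this time is minimal is arbitrary.

\subsection{Infinite and fractal blow-up sets}

Taking $K$ in Theorem~\ref{main} to be the stereographic image of a compact set, we obtain:

\begin{cor}
Let $n\ge4$. Every nonempty compact subset of $\R^{n-3}$ is, up to a smooth embedding, the blow-up set of a type I solution of \eqref{KS} with arbitrarily small mass, in some $C^\infty$ strictly convex domain. In particular, the blow-up set can have infinitely many isolated points, and it can be a Cantor set of any Hausdorff dimension in $[0,n-3]$.
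\end{cor}

\section{Remarks and discussion}

\begin{rem}
(i) {\bf(Role of the domain)} The equations have constant coefficients and no forcing. However, the domain depends on $K$, and $K$ lies on its boundary. We do not know whether such blow-up sets occur in the interior, in $\R^n$, or in an analytic domain.

(ii) {\bf(Dimension three)} The physical case $n=3$ is not covered, since $\Sigma$ then consists of two points. An analogous construction along a curve would have to start from planar blow-up, which is of type II, whereas our estimates use the type I rate throughout.
\end{rem}

\begin{rem}
{\bf(Related constructions)} Simon \cite{Simon} realized arbitrary closed sets as singular sets of stable minimal hypersurfaces, and Tsiamis \cite{Tsi} did so for mean curvature flow. These are the closest precedents known to us. Both perturb the ambient metric, while here the metric is Euclidean and only the boundary moves. For the semilinear heat equation, finite blow-up sets were prescribed by Merle \cite{Merle}.

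Several of our tools come from earlier work. Delaying a blow-up profile by a function that is flat on $K$ is the device used for wave equations in \cite{CMZ}, where the problem can be solved backward in time. A three-dimensional self-similar profile was lifted to four dimensions for the semilinear heat equation in \cite{MRS}. The decomposition in Section~\ref{seclin} is a linear form of inner-outer gluing (cf.~\cite{BDPM}). Gaussian moments were used for Keller-Segel blow-up criteria in \cite{BiZ}.
\end{rem}

\section{Ideas of proofs}

Near $\Sigma$, the unit ball resembles $\R^3_+\times\Sigma$, and $U(x,T-t+g(z))$ is an approximate solution. The errors excite the mode $\partial_\theta U$, which shifts the blow-up time of each section. This shift has to be cancelled at every tangential frequency $\xi$. The initial data are ill suited to this task, because diffusion reduces their influence by a factor of order $e^{-T\xi^2}$. The proof rests on three observations.
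\begin{itemize}
\item[(a)] A bump on the boundary of width $\lambda\lesssim1/\xi$ and slope $a$ shifts the blow-up time by a nonzero multiple of $a\lambda^2$. The multiple can be computed because the adjoint of the unstable mode is a Gaussian. Cancelling frequency $\xi$ therefore costs only a power of $\xi$, and smooth errors are corrected by a smooth boundary.
\item[(b)] Where $g\ll T-t$, the delay is a small perturbation. Where $g\gg T-t$, the aggregation terms are weak. Each section spends only a bounded logarithmic time between these regimes, so an energy estimate suffices there.
\item[(c)] The space $L^2(\R^3)$ is subcritical for the system. With enough tangential derivatives, the nonlinear problem is then solved by contraction.
\end{itemize}

Section~\ref{secprel} sets up the problem. Section~\ref{secproof} deduces Theorem~\ref{main} from the existence of a right inverse for the linearized operator. That inverse is built in Section~\ref{seclin} from a model problem, which is solved in Section~\ref{secmodel}. The appendix proves a local maximum estimate.

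\section{Preliminaries: geometry, approximate solution and function spaces}\label{secprel}

Let $m=n-3$, identify $\Sigma$ with $\mathbb S^m$, and denote the unit ball by $\B$. All unknowns and data are invariant under $O(2)$ acting on $p'$. The group $SO(m+1)$ acts on $p''$, and $R$ denotes any of its standard generators. We write $\|\cdot\|$ for the spatial $L^2$ norm and put $\theta=T-t$, where $T<1/4$ is small. Constants are independent of $T$ unless stated otherwise.

Fix a smooth nonincreasing function $\chi$ with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$, and set $\chi_r=\chi(|x|/r)$.

\subsection{The spectral input}

Let $U_0=U(\cdot,1)$ and $V_0=V(\cdot,1)$. In similarity variables, the linearization at \eqref{UV} is
$$\mathcal L\varphi=\Delta\varphi-\tfrac12y\cdot\nabla\varphi-\varphi-\nabla\cdot\bigl(\varphi\nabla V_0+U_0\nabla(-\Delta)^{-1}\varphi\bigr)\quad\hbox{in }L^2(\R^3).$$
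The following result is the only nonstandard one that we quote. (The operator in \cite{LZ} is $-\mathcal L$.)

\begin{theo}[{\cite[Theorem 1.2]{LZ}}]\label{thLZ}
For some $\delta_1>0$, the discrete spectrum of $\mathcal L$ in $\{\operatorname{Re}\lambda>-\delta_1\}$ is $\{1,\frac12\}$. The corresponding generalized eigenspaces are spanned by $2U_0+y\cdot\nabla U_0$ and by $\partial_1U_0,\partial_2U_0,\partial_3U_0$, respectively.
\end{theo}

The operator $\mathcal L_0=\Delta-\frac12y\cdot\nabla-1$ satisfies $\|e^{s\mathcal L_0}\|\le e^{-s/4}$. Moreover $(\mathcal L-\mathcal L_0)e^{s\mathcal L_0}$ is compact, with norm $O(s^{-1/2})$ as $s\to0$. By Duhamel's formula, $e^{s\mathcal L}-e^{s\mathcal L_0}$ is compact, so the essential growth bound of $e^{s\mathcal L}$ is at most $-1/4$. Let $\Pi$ be the spectral projection for the eigenvalue $1$. By \cite[Section V.3]{EN}, there is $\beta_0\in(0,1/8)$ such that
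\begin{equation}\label{gap}
\|e^{s\mathcal L}(1-\Pi)\varphi\|\le Ce^{-\beta_0s}\|\varphi\|\quad\hbox{for all even }\varphi\in L^2(\R^3).
\end{equation}
We fix
$$\gamma_0=\tfrac14-\tfrac{\beta_0}2,\qquad\gamma_1=\tfrac14-\tfrac{\beta_0}4,\qquad I=[\gamma_0,\gamma_1],\qquad\sigma=\tfrac12-2\gamma_1>0.$$

\subsection{Reduction to the ball}

We use the coordinates
$$p=(1-x_3)\bigl(x',\sqrt{1-|x'|^2}\,z\bigr),\qquad x=(x',x_3)\in\R^2\times[0,\infty),\quad z\in\Sigma,$$
in $\cO=\{|x'|<1/2,\ 0\le x_3<2/3\}$. Note that $|p''|>1/4$ in $\cO$. In these coordinates $\partial_\nu=-\partial_3$, and the Euclidean metric differs by a smooth $O(|x|)$ term from the product metric of
$$M=\R^3_+\times\Sigma .$$

From now on, $\dv W$ denotes the functional $\zeta\mapsto-\int W\cdot\nabla\zeta$ on $H^1$, and $\Delta=\dv\nabla$. Boundary conditions are thus part of the equations. For smooth $W$ on $M$ we have $\dv W=\nabla\cdot W+W_3\,\db$, where $\db$ is the surface measure on $\{x_3=0\}$.

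Let $h=h(x',z)$ be supported in $\{|x'|\le1/4\}$. We map $\B$ onto $\Omega_h$ by
$$\Phi(p)=\bigl(1-\eta(|p|)h(p/|p|)\bigr)p,$$
where $\eta$ is smooth, $\eta=0$ on $[0,1/2]$ and $\eta=1$ on $[3/4,1]$. Put
$$b=(D\Phi^TD\Phi)^{-1}-\mathrm{Id},\qquad c=(\mathrm{Id}+b)\nabla\log\det D\Phi.$$
Since $\Phi$ preserves rays, $\det D\Phi$ involves no derivative of $h$. Hence $b$ and $c$ are rational functions of $(h,\nabla h)$ with smooth coefficients. They vanish for $h=0$ and are supported in $\cO$. After pulling back by $\Phi$, problem \eqref{KS} becomes
\begin{equation}\label{pull}
\left\{\begin{array}{l}
u_t-\dv((\mathrm{Id}+b)J)-c\cdot J=0,\qquad J=\nabla u-u\nabla v,\\[1mm]
v-u-\dv((\mathrm{Id}+b)\nabla v)-c\cdot\nabla v=0 .
\end{array}\right.
\end{equation}
Let $b',c'$ be the parts of $b,c$ that are linear in $h$. Near $\Sigma$, the map $\Phi$ is $x_3\mapsto x_3+(1-x_3)h$. Setting
$$b_0=-(e_3\otimes\nabla h+\nabla h\otimes e_3),\qquad \hh=\sum_{i=0}^2|x'|^{i-1}|\nabla^ih|,$$
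we therefore have, near $\Sigma$,
\begin{equation}\label{bb}
|b'-b_0|+|x'||\nabla(b'-b_0)|\le C|x|\,\hh,\qquad |c'|\le C\hh .
\end{equation}

\subsection{The approximate solution}

The functions \eqref{UV} satisfy
\begin{equation}\label{ident}
\nabla V=-\frac{4x}S,\qquad J_0:=\nabla U-U\nabla V=\frac{8x}{S^2},\qquad -\Delta V=U,\qquad U_t=\dv J_0 .
\end{equation}
Choose a smooth $f_K:\overline\B\to[0,1]$ with $\partial_\nu f_K=0$ which, in $\cO$, is a function of $z$ alone with zero set $K$. Let $g=Te^{-1/f_K}$, extended by $0$ where $f_K=0$. Then
\begin{equation}\label{flat}
0\le g\le T,\qquad|\nabla^ig|\le C_i\,g|\log g|^{2i}.
\end{equation}
For a small $r>0$, define
$$\bar u=\chi_rU(x,\theta+g),\qquad\bar v=\chi_rV(x,\theta+g),\qquad\bar J=\nabla\bar u-\bar u\nabla\bar v,$$
$$\rho=(|x|^2+\theta)^{1/2},\qquad\rho_g=(|x|^2+\theta+g)^{1/2}.$$
The error is $E=(E_1,E_2)=(\dv\bar J-\bar u_t,\ \Delta\bar v-\bar v+\bar u)$. It has no boundary part, because $\partial_\nu\bar u=\partial_\nu\bar v=0$. By \eqref{ident}, it comes only from the cutoff, the $O(|x|)$ part of the metric, the term $\bar v$, and the derivatives of $g$. Using \eqref{flat}, we get
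\begin{equation}\label{bounds}
|\nabla^i\bar u|\le C\rho_g^{-2-i},\qquad|\nabla^{i+1}\bar v|\le C\rho_g^{-1-i},\qquad|E_1|\le C\rho_g^{-3},\qquad|E_2|\le C\rho_g^{-1}.
\end{equation}
In $\{|x|\le r\}$ these constants do not depend on $r$. Again by \eqref{flat}, \emph{the same bounds hold after applying any number of fields $R$, up to a power of $|\log\theta|$.}

Put $u=\bar u+\phi$, $v=\bar v+\psi$ and $X=(\phi,\psi,h)$. Then \eqref{pull} takes the form
\begin{equation}\label{eqX}
\LL X=E+\cN(X),
\end{equation}
where $\cN$ collects the terms that are at least quadratic and, with $\cK(\phi,\psi)=\phi\nabla\bar v+\bar u\nabla\psi$,
\begin{equation}\label{defL}
\LL X=\Bigl(\phi_t-\dv\bigl(\nabla\phi-\cK(\phi,\psi)+b'\bar J\bigr)-c'\cdot\bar J,\ \ \psi-\phi-\dv(\nabla\psi+b'\nabla\bar v)-c'\cdot\nabla\bar v\Bigr).
\end{equation}

\subsection{Function spaces}

The following definitions are used on $\B$ and on $M$. Let $\|\zeta\|_{1,\theta}^2=\|\nabla\zeta\|^2+\theta^{-1}\|\zeta\|^2$, and let $\|\cdot\|_{-1,\theta}$ be the dual norm. For $\gamma>0$, set
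$$\|F\|_{Y_\gamma}^2=\int_0^T\theta^{2\gamma}\|F\|_{-1,\theta}^2\,dt,\qquad
\|\phi\|_{X_\gamma}^2=\sup_t\theta^{2\gamma}\|\phi\|^2+\int_0^T\theta^{2\gamma}\|\phi\|_{1,\theta}^2\,dt+\|\phi_t\|_{Y_\gamma}^2 .$$
Testing with $\theta^{2\gamma}\phi$ gives the heat estimate
\begin{equation}\label{heat}
\|\phi\|_{X_\gamma}\le C\bigl(T^\gamma\|\phi(0)\|+\|\phi_t-\Delta\phi\|_{Y_\gamma}\bigr).
\end{equation}
For the elliptic equation, let $\|f\|_*$ be the infimum of $\|f_0\|+\|f_1\|_{H^1}$ over all representations $f=f_0+\dv f_1$. Regularity for the Neumann problem gives $\|(1-\Delta)^{-1}f\|_{H^2}\le C\|f\|_*$. For $\gamma\in I$, we also set
$$[w]_\gamma^2=\sup_t\theta^{2\gamma}w(t)^2+\int_0^T\theta^{2\gamma-1}w(t)^2\,dt,\qquad
\|h\|_\gamma^2=\sum_{i=0}^4\int_{\R^2\times\Sigma}|x'|^{2i-5+4\gamma}|\nabla^ih|^2 .$$
The spaces $\cX_\gamma$ of unknowns $(\phi,\psi,h)$ and $\cY_\gamma$ of data $(F,f)$ have the norms
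$$\|\phi\|_{X_\gamma}+\bigl[\|\psi\|_{H^2}\bigr]_\gamma+\|h\|_\gamma\qquad\hbox{and}\qquad\|F\|_{Y_\gamma}+\bigl[\|f\|_*\bigr]_\gamma .$$
These norms decrease as $\gamma$ increases.

Sobolev's inequalities in $x$ give, on $\cO$ or $M$,
\begin{equation}\label{sob}
\|\rho^{-2}w\|\le C\theta^{-1/2}\|w\|_{H^1},\qquad\|\rho^{-2}w\|\le C\theta^{-1/4}\|w\|_{H^2}.
\end{equation}
Integrating first in $x_3$ and then in $\theta$, and using $0<\gamma<1/4$, we find
\begin{equation}\label{hest}
\int_0^T\theta^{2\gamma}\|\hh\rho^{-3}\|^2dt+\bigl[\|\hh\,|x'|^{-1}\rho^{-1}\|\bigr]_\gamma^2\le C\int_{\R^2\times\Sigma}|x'|^{4\gamma-3}\hh^2\le C\|h\|_\gamma^2 .
\end{equation}
By \eqref{bounds}, \eqref{sob} and \eqref{hest}, the operator $\LL:\cX_\gamma\to\cY_\gamma$ is bounded.

A linear operator $\mathcal T$ between these scales of spaces is called \emph{regular} if the following hold, with bounds independent of $T$:
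\begin{itemize}
\item $\mathcal T$ is bounded from index $\gamma$ to index $\gamma$, uniformly for $\gamma\in I$;
\item whenever $\gamma'<\gamma$ in $I$, the map $SO(m+1)\ni Q\mapsto\mathcal T^Q:=Q\mathcal TQ^{-1}$ is $C^\infty$ in the operator norm from index $\gamma'$ to index $\gamma$.
\end{itemize}
Sums and products of regular operators are regular, as one sees by inserting intermediate indices. If a regular operator has an inverse which is uniformly bounded at all indices, then this inverse is regular. This follows by induction from $(\mathcal T^Q)^{-1}-(\mathcal T^{Q'})^{-1}=(\mathcal T^Q)^{-1}(\mathcal T^{Q'}-\mathcal T^Q)(\mathcal T^{Q'})^{-1}$. The operator $\LL$ is regular, since conjugation merely rotates $g$, and differentiating the coefficients in $Q$ costs only powers of $|\log\theta|$.

\section{Prescribed blow-up set: Proof of Theorem~\ref{main}}\label{secproof}

Let $(Y_k)$ be an orthonormal basis of $L^2(\Sigma)$ with $-\Delta_\Sigma Y_k=\mu_kY_k$, and put $\xi_k=(1+\mu_k)^{1/2}$. Fix a radial function $h_*\in C_c^\infty(\{1<|x'|<2\})$ with $h_*\ge0$, $h_*\not\equiv0$. The main ingredient is the following.

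\begin{prop}\label{inverse}
There exist $\ell,\xi_*\in(0,1)$ with the following property. For every sufficiently small $r$ and all $T\le T_0(r)$, the operator $\LL$ has a regular right inverse $\cS:\cY_\gamma\to\cX_\gamma$. Every element $(\phi,\psi,h)$ of its range satisfies
\begin{equation}\label{formh}
h=\sum_{\xi_k\sqrt T>\xi_*}a_k\,\ell_k\,h_*(x'/\ell_k)\,Y_k(z),\qquad\ell_k=\ell\min(\sqrt T,\xi_k^{-1}),
\end{equation}
\begin{equation}\label{formphi}
\phi(0)=A(z)\,T^{-1}\chi_{\sqrt T}+\chi_r\,h\,\partial_3U(x,T),
\end{equation}
for some real numbers $a_k$ and some $A\in C^\infty(\Sigma)$.
\end{prop}

We also need a local maximum estimate. For $a\ge0$, let $P_\lambda$ be the set of $(x,z,t)\in\R^3\times\R^m\times(-\lambda^2,0)$ such that $|x_i|,|z_i|<\lambda$ for all $i$ and $x_3>-a$.

\begin{lem}\label{moser}
Let $s>4$ and let $w$ be an energy solution in $P_1$ of
$$w_t=\dv(\mathsf A\nabla w+wW_1+F_1)+\mathsf a\cdot\nabla w+wW_0+F_0,$$
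with the natural boundary condition on $\{x_3=-a\}$. Assume that $\mathsf A$ is uniformly elliptic, that $\mathsf A,\mathsf a$ are bounded, and that $W_i,F_i$ belong to $\mathcal M=L^s_tL^\infty_zL^6_x(P_1)$. Then
$$\|w\|_{L^\infty(P_{1/2})}\le C\bigl(\|w\|_{L^2(P_1)}+\|F_0\|_{\mathcal M}+\|F_1\|_{\mathcal M}\bigr),$$
where $C$ depends only on $n$, $s$ and the bounds for $\mathsf A,\mathsf a,W_0,W_1$.
\end{lem}

We postpone the proofs of these two results.

\begin{proof}[Proof of Theorem~\ref{main}] Fix a small $r$.

{\bf Step 1.} {\it Tangential derivatives.} The fields $R$ degenerate on $\{p''=0\}$, so we add \emph{far fields}. These are the products of $\chi(8|p''|)$ with the generators of $SO(n)$ and with the fields $(1-|p|^2)\partial_{p_i}$. They are tangent to $\partial\B$ and vanish in $\cO$, and we let them annihilate $h$. Let $Z$ denote any field of either kind; it acts on functionals by transposition.

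We can cover $\overline\B$ by finitely many charts $(x,z)\in\R^3\times\R^m$, with boundary $\{x_3=0\}$, in which each $\partial_{z_i}$ is a smooth combination of the fields $Z$. In such a chart, $m$ of these derivatives turn an $L^2_z$ bound into an $L^\infty_z$ bound. Let $N=2m$, $\eps_0=(\gamma_1-\gamma_0)/(2N)$ and $I'=[\gamma_0,\frac12(\gamma_0+\gamma_1)]$. For $\gamma\in I'$, define
$$\|X\|_{N,\gamma}=\sum_{|\alpha|\le N}\|Z^\alpha X\|_{\cX_{\gamma+\eps_0|\alpha|}},$$
and similarly for data $D=(F,f)$. We claim that, for $\gamma,\gamma'\in I'$,
\begin{equation}\label{SN}
\|\cS D\|_{N,\gamma}\le C\|D\|_{N,\gamma},\qquad
\|[R^\alpha,\cS]D\|_{N,\gamma}\le C_{\alpha,\gamma,\gamma'}\sum_{|\beta|<|\alpha|}\|R^\beta D\|_{N,\gamma'}\quad\hbox{if }\gamma'<\gamma .
\end{equation}

For derivatives made only of rotations, this follows from the regularity of $\cS$ and Leibniz' rule. A derivative $Z^\alpha$ containing a far field is supported in $\{|p''|\le1/4\}$. There $\phi(0)=0$, and $\LL X=D$ reduces to $\phi_t-\Delta\phi=F$, $\psi-\Delta\psi=\phi+f$. The commutator $[Z^\alpha,\Delta]$ is a sum of terms $\dv(a\nabla Z^\beta\,\cdot)+a'\cdot\nabla Z^\beta$ with $|\beta|<|\alpha|$ and smooth coefficients. The first bound thus follows by induction on $|\alpha|$ from \eqref{heat} and the elliptic estimate, using difference quotients along the flows of the fields. The same argument applies to $[R^\alpha,\cS]D$, which solves the homogeneous equations in this region.

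\smallskip
{\bf Step 2.} {\it Nonlinear terms.} We claim that $\cN$ is analytic near $0$ for the norms $\|\cdot\|_{N,\gamma}$, uniformly in $T$ and $\gamma\in I'$.

Consider first the flux $\phi\nabla\psi$. For fixed $z$ in a chart,
$$\|\phi\nabla\psi\|_{L^2_x}\le\|\phi\|_{L^3_x}\|\nabla\psi\|_{L^6_x}\le C\theta^{1/4}\bigl(\|\nabla\phi\|_{L^2_x}+\theta^{-1/2}\|\phi\|_{L^2_x}\bigr)\|\nabla\psi\|_{H^1_x}.$$
After applying $Z^\alpha$, one factor carries at most $m$ derivatives, and we estimate it in $L^\infty_z$. Since $\gamma_0+\frac14=2\gamma_1$, this bounds $\theta^{\gamma_0}Z^\alpha(\phi\nabla\psi)$ in $L^2_tL^2$ by $C\|X\|^2_{N,\gamma}$.

Every other term is built from a product $\mathfrak bW$, where $\mathfrak b$ is a rational function of $(h,\nabla h)$ with smooth coefficients, vanishing at $0$. In the first equation, $W$ is one of
$$\nabla\phi,\quad\phi\nabla\bar v,\quad\bar u\nabla\psi,\quad\phi\nabla\psi,\quad h\bar J,\quad\nabla h\otimes\bar J,$$
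and is measured in $L^2(\theta^{2\gamma}dt;L^2)$. In the second, $W$ is one of $\nabla\psi$, $h\nabla\bar v$, $\nabla h\otimes\nabla\bar v$, and is measured by $[\|W\|_{H^1}]_\gamma$. By \eqref{bounds}, \eqref{sob} and \eqref{hest}, each $Z^\alpha W$ is controlled at the index $\gamma+\eps_0|\alpha|$. Indeed, logarithms appear only when a derivative falls on $\bar u$ or $\bar v$, and the unknown is then available at a smaller index.

To handle $\mathfrak b$, put
$$\mathfrak n(\mathfrak b)(z)=\sup_x|x'|^{-\sigma}\bigl(|\mathfrak b|+|x'||\nabla\mathfrak b|\bigr).$$
Sobolev's inequality on dyadic annuli of $\R^2$ gives $\|\mathfrak n(h)+\mathfrak n(\nabla h)\|_{L^2(\Sigma)}\le C\|h\|_{\gamma_1}$. The norm $\sum_{|\alpha|\le N}\|\mathfrak n(R^\alpha\mathfrak b)\|_{L^2(\Sigma)}$ defines a Banach algebra, so $\mathfrak b$ depends analytically on $h$ in this norm. Also $\||x'|^{\sigma-1}W\|_{L^2_x}\le C\|W\|_{H^1_x}$. Hence, for fixed $z$,
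$$\|\mathfrak bW\|_{L^2_x}\le\mathfrak n(\mathfrak b)\|W\|_{L^2_x},\qquad\|\nabla(\mathfrak bW)\|_{L^2_x}\le C\mathfrak n(\mathfrak b)\bigl(\|W\|_{L^2_x}+\|\nabla W\|_{L^2_x}\bigr).$$
In a term $Z^{\alpha_1}\mathfrak b\,Z^{\alpha_2}W$, we put the first factor in $L^\infty_z$ if $|\alpha_1|\le m$. Otherwise we put the second one in $L^\infty_z$, which uses at most $|\alpha_1|+|\alpha_2|$ derivatives of $W$. This proves the claim.

If $\bar u,\bar v$ are replaced by their rotational derivatives, the same estimates hold with an arbitrarily small loss in $\gamma$.

\smallskip
{\bf Step 3.} {\it Fixed point.} By \eqref{bounds}, we have $\|R^\alpha E\|_{N,\gamma_0}\le C_\alpha T^{\gamma_0/2}$ for every $\alpha$. For small $T$, the iterates
$$X_0=0,\qquad X_{i+1}=\cS(E+\cN(X_i))$$
therefore satisfy $\|X_i\|_{N,\gamma_0}\le CT^{\gamma_0/2}$ and converge to a solution $X=(\phi,\psi,h)$ of \eqref{eqX} in the range of $\cS$. Moreover $\cS\cN'(X_i)$ has norm at most $1/2$ for each of the norms $\|\cdot\|_{N,\gamma}$, $\gamma\in I'$. In every chart,
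\begin{equation}\label{mixed}
\|\phi(t)\|_{L^\infty_zL^2_x}+\|\nabla\psi(t)\|_{L^\infty_zL^6_x}\le C\theta^{-\gamma_1}.
\end{equation}

\smallskip
{\bf Step 4.} {\it Smoothness of the domain.} For $|\alpha|\ge1$, write
$$R^\alpha X_{i+1}=\cS\cN'(X_i)R^\alpha X_i+\mathcal R_{\alpha,i}.$$
Let $\gamma_0<\gamma'<\gamma$ in $I'$. By \eqref{SN} and Step 2, $\|\mathcal R_{\alpha,i}\|_{N,\gamma}$ is bounded in terms of the norms $\|R^\beta X_i\|_{N,\gamma'}$ with $|\beta|<|\alpha|$. The factor $1/2$ of Step 3 does not depend on $\alpha$. By induction on $|\alpha|$, we get $\sup_i\|R^\alpha X_i\|_{N,\gamma}\le C_{\alpha,\gamma}$ for all $\alpha$ and all $\gamma\in I'\setminus\{\gamma_0\}$, without decreasing $T$.

Since $\Delta_\Sigma$ is a sum of squares of fields $R$, the coefficients in \eqref{formh} satisfy $\sum_ka_k^2\xi_k^{2i}\le C_i$ for all $i$. Only frequencies $\xi_k>\xi_*T^{-1/2}$ occur, and for these $\ell_k\ge\ell\xi_*/\xi_k$. Therefore the series \eqref{formh} converges in $C^\infty$, and
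\begin{equation}\label{hsmall}
\|h\|_{C^i}\le C_iT\quad\hbox{for all }i.
\end{equation}
Each term vanishes near $\Sigma$, so $h$ vanishes to infinite order on $\Sigma$.

\smallskip
{\bf Step 5.} {\it Sign and mass.} By \eqref{formphi}, \eqref{mixed} and \eqref{hsmall}, we have $|A|\le CT^{1/4-\gamma_1}$. Since $g\le T$, the function $U(x,T+g)$ is comparable to $(|x|^2+T)^{-1}$. Thus $|\phi(0)|\le\frac12\bar u(0)$ for small $T$. It follows that $u(0)\ge0$ and $0<\int u(0)\le Cr$, with $C$ independent of $r$. We choose $r$ and then $T$ so that $Cr<\eps$ and $\|h\|_{C^j}<\eps$. From now on, constants may depend on $T$.

The pair $(u,v)$ is an energy solution of \eqref{pull}, and its mass in $\Omega_h$ is conserved. By \eqref{mixed}, we have $\int|\nabla v|^2w^2\le C\|w\|\|w\|_{H^1}$, locally uniformly for $t<T$. Testing with the negative part of $u$ and using Gronwall's lemma, we obtain $u\ge0$.

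\smallskip
{\bf Step 6.} {\it Pointwise estimate.} With $G=\nabla\phi-\phi\nabla v-\bar u\nabla\psi$, the function $\phi$ solves
$$\phi_t=\dv\bigl((\mathrm{Id}+b)G+b\bar J\bigr)+c\cdot(G+\bar J)+E_1,$$
where now $|b|\le C|x|$ and $|c|\le C$. Fix $p_0\in\overline\B$ and $t_0\in[T/4,T)$. Let $\lambda=c_0\min(\rho_g(p_0,t_0),r)$, where $c_0$ is small and $\rho_g:=1$ outside $\cO$. By \eqref{flat}, $\sqrt g$ is Lipschitz. Hence $\rho_g\ge\lambda$ on the backward cylinder of radius $\lambda$ at $(p_0,t_0)$.

Rescale this cylinder to $P_1$, with time variable $\tau$, and let $w=\lambda^2\phi$. As $\theta\ge\lambda^2|\tau|$, estimate \eqref{mixed} gives, in the rescaled variables,
$$\|w\|_{L^\infty_zL^2_x}+\|\lambda\nabla\psi\|_{L^\infty_zL^6_x}\le C\lambda^{\sigma}|\tau|^{-\gamma_1}.$$
The function $|\tau|^{-\gamma_1}$ belongs to $L^s(-1,0)$ for some $s>4$. By \eqref{bounds}, $\lambda^2\bar u$ and $\lambda\nabla\bar v$ are bounded, while $\lambda^3|b\bar J|+\lambda^4|\bar J|+\lambda^4|E_1|\le C\lambda$. Lemma~\ref{moser} then yields
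\begin{equation}\label{point}
|u-\bar u|\le C\rho_g^{-2+\sigma}\quad\hbox{in }\B\times[T/4,T).
\end{equation}

In particular $u$ is locally bounded in time on $[T/4,T)$. By standard regularity, the strong maximum principle and Hopf's lemma, $u\circ\Phi^{-1}$ is a smooth positive solution of \eqref{KS} in $\overline{\Omega_h}\times(T/4,T)$. We take $T/2$ as the new initial time.

The map $\Phi$ fixes $\Sigma$, preserves $z$, and satisfies $d(\Phi(p))=|x|+O(|x|^2)$. So \eqref{point} gives \eqref{macro}. It also shows that $u$ stays bounded away from $K$, whereas $u(z,t)\to\infty$ for $z\in K$; this is (i). Finally, $\max\bar u=6/\theta$ and $|u-\bar u|\le C\theta^{-1+\sigma/2}$, which gives (ii).
\end{proof}

\section{Linear theory in the ball: Proof of Proposition~\ref{inverse}}\label{seclin}

Let $\LL_0$ be the operator \eqref{defL} on $M$, with $\bar u,\bar v,b',c'$ replaced by $U(x,\theta),V(x,\theta),b_0,0$. The next result is proved in Section~\ref{secmodel}.

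\begin{prop}\label{model}
There exist $\ell,\xi_*\in(0,1)$ and, for small $T$, a linear map $(F,f)\mapsto(\phi,\psi,h)$ such that
$$\LL_0(\phi,\psi,h)=(F,\ f+h\partial_3V).$$
This map commutes with $SO(m+1)$ and is bounded from $\cY_\gamma(M)$ to $\cX_\gamma(M)$, uniformly in $T$ and $\gamma\in I$. Moreover $h$ has the form \eqref{formh}, and $\phi(0)=AT^{-1}\chi_{\sqrt T}+h\partial_3U$ with $A\in C^\infty(\Sigma)$.
\end{prop}

The model is accurate where $|x|$ and $g/\theta$ are small. The remaining region is treated by the following lemma. In this section $C$ is independent of $r$ and $\delta$, while $C'$ may depend on them.

\begin{lem}\label{outer}
Let $\delta>0$ be small, let $\kappa=\chi(8g/(\delta\theta))$ and let $T\le T_0(r,\delta)$. For $\gamma\in I$ and $D=(F,f)\in\cY_\gamma(\B)$, the problem
\begin{equation}\label{out}
\phi_t-\Delta\phi+\dv\bigl((1-\kappa)\cK(\phi,\psi)\bigr)=F,\qquad\psi-\Delta\psi-\phi=f,\qquad\phi(0)=0
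\end{equation}
has a unique solution, and $\|(\phi,\psi,0)\|_{\cX_\gamma}\le C'\|D\|_{\cY_\gamma}$. If $D$ vanishes in $\{|x|<r/2,\ g<\delta\theta\}$, then
\begin{equation}\label{leak}
\|\dv(\kappa\,\cK(\phi,\psi))\|_{Y_\gamma}\le C'T^{1/8}\|D\|_{\cY_\gamma}.
\end{equation}
\end{lem}

\begin{proof}
Existence and uniqueness for $t<T$ are standard, so we only prove the estimates.

$\bullet$ \emph{Localizing the elliptic equation.} Call a weight $\varpi$ admissible if $0\le\varpi\le1$, $\partial_\nu\varpi=0$ and $|\nabla^i\varpi|\le C'\theta^{-1/16}$ for $1\le i\le3$. By \eqref{flat}, this holds for every smooth $[0,1]$-valued function of $g/\theta$ which is constant near $0$ and near $\infty$.

Suppose that $\Psi=(1-\Delta)^{-1}\tilde f$ and $\varpi\tilde f\in L^2$. Then
$$(1-\Delta)(\varpi\Psi)=\varpi\tilde f-2\nabla\varpi\cdot\nabla\Psi-\Psi\Delta\varpi,$$
and the last two terms have $H^1$ norm at most $C'\theta^{-1/16}\|\tilde f\|_*$. By $H^3$ regularity and the second inequality in \eqref{sob},
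\begin{equation}\label{split}
\varpi\nabla\Psi=w_1+w_2,\qquad\|w_1\|_{H^1}\le C\|\varpi\tilde f\|,\qquad\|\bar uw_2\|\le C'\theta^{-3/8}\|\tilde f\|_* .
\end{equation}

$\bullet$ \emph{Weighted energy inequality.} Write $\psi=\psi^\phi+\psi^f$, with $\psi^\phi=(1-\Delta)^{-1}\phi$, and set
$$\tilde F=F-\dv\bigl((1-\kappa)\bar u\nabla\psi^f\bigr).$$
Pick $\vartheta_0\in C_c^\infty((0,\infty);[0,1])$ equal to $1$ on $[\delta/8,1/\delta]$, and put $\vartheta=\vartheta_0(g/\theta)$. On the support of $1-\kappa$, either $\vartheta=1$ or $g\ge\theta/\delta$. Moreover
$$\|\bar u\|_{L^3_x}\le C(\theta+g)^{-1/2},\qquad|\nabla\bar v|\le C(\theta+g)^{-1/2}+C'.$$
Applying \eqref{split} with the weights $\vartheta\varpi$ and $\varpi$, we obtain
\begin{equation}\label{band}
\|\varpi(1-\kappa)\cK(\phi,\psi^\phi)\|^2\le\frac C\theta\bigl(\|\vartheta\varpi\phi\|^2+\delta\|\varpi\phi\|^2\bigr)+C'\theta^{-3/4}\|\phi\|^2 .
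\end{equation}

For a large constant $C_0$, let
$$\varpi_1=\exp\Bigl(-C_0\int_0^{g/\theta}\vartheta_0(\tau)^2\frac{d\tau}\tau\Bigr),\qquad\omega=\chi_{r/8}\,\chi\Bigl(\frac{4g}{\delta\theta}\Bigr),\qquad\varpi_2=\omega\varpi_1 .$$
Both $\varpi_1$ and $\varpi_2$ are admissible and satisfy $\varpi_t\le-C_0\theta^{-1}\vartheta^2\varpi$. Also $\varpi_1\ge1/C'$. Test \eqref{out} with $\varpi^2\phi$. The term containing $\varpi_t$ absorbs the first term in \eqref{band}. For small $\delta$, we get
$$\frac d{dt}\|\varpi\phi\|^2\le\frac\gamma\theta\|\varpi\phi\|^2+C'\theta^{-3/4}\|\phi\|^2+C\|\varpi\tilde F\|_{-1,\theta}^2 .$$
Multiplying by $\theta^{2\gamma}$ and integrating over any interval $(0,t)$, we deduce that
\begin{equation}\label{wen}
\int_0^t\theta^{2\gamma-1}\|\varpi\phi\|^2\le C'T^{1/4}\int_0^t\theta^{2\gamma-1}\|\phi\|^2+C\|\varpi\tilde F\|_{Y_\gamma}^2 .
\end{equation}

$\bullet$ \emph{Conclusion.} Take $\varpi=\varpi_1$. For small $T$, \eqref{wen} bounds $\int\theta^{2\gamma-1}\|\phi\|^2$ by $C'\|D\|^2_{\cY_\gamma}$. The first assertion then follows from \eqref{sob} and \eqref{heat}.

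Under the support assumption we have $\omega F=\omega f=0$, so \eqref{split} gives $\|\varpi_2\tilde F\|_{-1,\theta}\le C'\theta^{-3/8}\|f\|_*$. Hence \eqref{wen} with $\varpi=\varpi_2$ yields
$$\int_0^T\theta^{2\gamma-1}\|\omega\phi\|^2\le C'T^{1/4}\|D\|^2_{\cY_\gamma}.$$
On the support of $\kappa$, either $\omega=1$ or $|x|\ge r/8$, and in the latter case $\bar u+|\nabla\bar v|\le C'$. Using \eqref{split} once more, we find
$$\|\kappa\,\cK(\phi,\psi)\|\le C\theta^{-1/2}\|\omega\phi\|+C'\theta^{-3/8}\bigl(\|\phi\|+\|f\|_*\bigr),$$
and \eqref{leak} follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{inverse}]
Let $D\in\cY_\gamma(\B)$ and $T\le r^2$. By Hardy's inequality in $x$, multiplication by $\chi_r$ is bounded on $\cY_\gamma$ uniformly in $r$. We regard $\chi_rD$ as data on $M$, identifying functionals so that functions correspond to themselves. Let $(\phi,\psi,h)$ be given by Proposition~\ref{model}, and set
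$$X^{(1)}=(\chi_r\phi,\chi_r\psi,h).$$
Let $\LL_1$ be the operator $\LL$ with $g$ replaced by $g_1=g\chi(g/(\delta\theta))$ in its coefficients. We claim that $D_1:=\chi_{r/2}(D-\LL_1X^{(1)})$ satisfies
\begin{equation}\label{D1}
\|D_1\|_{\cY_\gamma}\le\bigl(C(r+\delta)+C'T^{1/4}\bigr)\|D\|_{\cY_\gamma}.
\end{equation}

On the support of $\chi_{r/2}$ we have $\chi_r=1$, so that
$$D-\LL_1X^{(1)}=(\LL_0-\LL_1)(\phi,\psi,h)-(0,h\partial_3V).$$
There are three kinds of terms.
\begin{itemize}
\item The change of metric produces terms $\dv(aW)+a'\cdot W$, where $W$ is one of the two fluxes in \eqref{defL}, $|a|\le C|x|$ and $|\nabla a|+|a'|\le C$. They gain a factor $Cr$. In the first equation this is because $\theta^{1/2}\le r$, and in the second because $\|W\|_{L^2(|x|\le r)}\le Cr\|W\|_{H^1}$.
\item The terms containing $b'-b_0$, $c'$ or $h\partial_3V$ gain a factor $Cr$, by \eqref{bb} and \eqref{hest}.
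\item We have $0\le g_1\le2\delta\theta$ and $|\nabla^ig_1|\le C'\theta|\log\theta|^{2i}$. So the shift by $g_1$ changes $U,\nabla U,\nabla V,\nabla^2V$ by at most $C\delta+C'T^{1/4}$ times $\rho^{-2},\rho^{-3},\rho^{-1},\rho^{-2}$, respectively. These terms are estimated by \eqref{sob} and \eqref{hest}.
\end{itemize}
This proves \eqref{D1}.

The remaining error is
$$D_2=D-\LL X^{(1)}-D_1=(1-\chi_{r/2})(D-\LL_1X^{(1)})+(\LL_1-\LL)X^{(1)}.$$
It vanishes in $\{|x|<r/2,\ g<\delta\theta\}$ and has norm at most $C'\|D\|_{\cY_\gamma}$. Let $X^{(2)}=(\phi_2,\psi_2,0)$ solve \eqref{out} with data $D_2$, and put $\mathcal PD=X^{(1)}+X^{(2)}$. Then
$$D-\LL\mathcal PD=D_1-\bigl(\dv(\kappa\,\cK(\phi_2,\psi_2)),0\bigr).$$
Choose $r$ and $\delta$ small, and then $T$ small. By \eqref{D1} and \eqref{leak}, $\|\mathrm{Id}-\LL\mathcal P\|\le1/2$ on $\cY_\gamma$ for all $\gamma\in I$. Hence $\cS=\mathcal P(\LL\mathcal P)^{-1}$ is a right inverse of $\LL$, and its range satisfies \eqref{formh} and \eqref{formphi}.

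It remains to check regularity. The map $D\mapsto X^{(1)}$ commutes with rotations. The operator $\LL_1$ and the operator in \eqref{out} are regular for the same reason as $\LL$. Since regularity is preserved by sums, products and uniformly bounded inverses, $\mathcal P$ and $\cS$ are regular.
\end{proof}

\section{Boundary control of the unstable modes: Proof of Proposition~\ref{model}}\label{secmodel}

\subsection{Reduction to one tangential frequency}

As in Hadamard's variational formula, we first move $h$ into the boundary conditions. Put $q=x'\cdot\nabla_{x'}h-h$. For a radial field $W=x\,\mathfrak w(|x|)$, a direct computation gives
$$\dv\bigl(h\partial_3W+W_3\nabla h+b_0W\bigr)=\dv\bigl(h\partial_3W-(\nabla h\cdot W)e_3\bigr)=h\,\partial_3(\nabla\cdot W)-q\,\mathfrak w\,\db .$$
Apply this to $J_0$ and $\nabla V$, using \eqref{ident}. It shows that $(\phi+h\partial_3U,\psi+h\partial_3V,h)$ solves the equation of Proposition~\ref{model} if and only if
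\begin{equation}\label{had}
\left\{\begin{array}{l}
\phi_t-\Delta\phi+\dv(\phi\nabla V+U\nabla\psi)=F-8qS^{-2}\db,\\[1mm]
\psi-\Delta\psi-\phi=f+4qS^{-1}\db .
\end{array}\right.
\end{equation}
By \eqref{hest}, the norm of $(h\partial_3U,h\partial_3V,0)$ in $\cX_\gamma$ is at most $C\|h\|_\gamma$. The same bound holds for $[\|qS^{-1}\db\|_*]_\gamma$, since $\|qS^{-1}\db\|_*\le C\|q/S\|_{H^1}$. By \eqref{sob}, we may absorb $\dv(U\nabla(1-\Delta)^{-1}f)$ into $F$. So we may assume $f=0$, and it suffices to solve \eqref{had} with $\|\phi\|_{X_\gamma}+\|h\|_\gamma\le C\|F\|_{Y_\gamma}$.

Expand in the basis $(Y_k)$. For the $k$-th component, let $\theta_k=\min(T,\xi_k^{-2})$ and rescale
$$x\to x/\sqrt{\theta_k},\quad\theta\to\theta/\theta_k,\quad\phi\to\theta_k\phi,\quad F\to\theta_k^2F,\quad h\to h/\sqrt{\theta_k}.$$
The norms of $\phi$ and $F$ are both multiplied by $\theta_k^{1/4-\gamma}$. The new parameters $\mu=\mu_k\theta_k$, $\xi=\xi_k\sqrt{\theta_k}$ and $T'=T/\theta_k$ satisfy
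\begin{equation}\label{param}
0\le\mu\le\xi^2\le1,\qquad T'\ge1,\qquad\mu\ge\tfrac12\ \hbox{ if }T'>1 .
\end{equation}
We now work on $\R^3_+$ for $0<\theta\le T'$, with $\|\zeta\|_{1,\theta}^2=\|\nabla\zeta\|^2+(\mu+\theta^{-1})\|\zeta\|^2$. Setting $G_\xi=(\xi^2-\Delta)^{-1}$, system \eqref{had} becomes $L\phi=F+F_h$, where
\begin{gather*}
L\phi=\phi_t-\Delta\phi+\mu\phi+\dv(\phi\nabla V+U\nabla G_\xi\phi)-\mu UG_\xi\phi,\\
F_h=-8qS^{-2}\db-\dv(U\nabla\psi_h)+\mu U\psi_h,\qquad\psi_h=G_\xi(4qS^{-1}\db).
\end{gather*}
We denote by $L_*$ the operator $L$ with $\mu=\xi=0$.

\subsection{The solvability condition}

Let $\Gamma=\theta^{1/2}e^{-|x|^2/4\theta}$. From \eqref{UV} one checks that
\begin{equation}\label{gauss}
U\nabla\Gamma=\nabla\Bigl(\frac{4\Gamma}S\Bigr),\qquad\Gamma_t+\Delta\Gamma+\nabla V\cdot\nabla\Gamma+\frac{4\Gamma}S=0 .
\end{equation}
Consequently,
\begin{equation}\label{cons}
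\frac d{dt}\langle\phi,\Gamma\rangle=\langle L_*\phi,\Gamma\rangle .
\end{equation}
In similarity variables, this says that $e^{-|y|^2/4}$ is an eigenfunction of $\mathcal L^*$ with eigenvalue $1$. By Theorem~\ref{thLZ}, its orthogonal complement is $\ker\Pi$.

\begin{lem}\label{lem0}
Let $\gamma\ge\gamma_0$, $\gamma\ne5/4$. Suppose that $L_*\phi=F\in Y_\gamma$ for $0<\theta\le1$, with $\phi=\phi_1\in L^2$ at $\theta=1$. If $\gamma<5/4$, then $\Lambda=\lim_{\theta\to0}\langle\phi,\Gamma\rangle$ exists. If $\gamma>5/4$, or if $\gamma<5/4$ and $\Lambda=0$, then
$$\|\phi\|_{X_\gamma}\le C\bigl(\|\phi_1\|+\|F\|_{Y_\gamma}\bigr),$$
with $C$ locally uniform in $\gamma$.
\end{lem}

\begin{proof}
The limit exists by \eqref{cons}, because $\|\Gamma\|_{1,\theta}\le C\theta^{3/4}$. Subtract the solution of the heat equation with the same data. It is controlled by \eqref{heat}, and it does not affect $\Lambda$, since $\|\Gamma\|=C\theta^{5/4}$. This reduces the estimate to the case $\phi_1=0$, $\int\theta^{2\gamma+1}\|F\|^2dt\le1$.

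Extend evenly in $x_3$, and put $\phi=\theta^{-1}\varphi(x/\sqrt\theta,s)$, $s=-\log\theta$, $\beta=\frac14-\gamma<\beta_0$. Then $\varphi$ is even, by the $O(2)$ invariance, and
$$\varphi_s=\mathcal L\varphi+\hat F,\qquad\int_0^\infty e^{2\beta s}\|\hat F\|^2ds\le C .$$
By \eqref{gap} and Young's inequality, $e^{\beta s}(1-\Pi)\varphi$ is bounded in $L^2_sL^2$. For the other component we have
$$\Pi\varphi(s)=\int_0^se^{s-\tau}\Pi\hat F\,d\tau,\qquad\hbox{and}\qquad\Pi\varphi(s)=-\int_s^\infty e^{s-\tau}\Pi\hat F\,d\tau\quad\hbox{if }\Lambda=0 .$$
We use the first formula when $\beta<-1$ and the second when $\beta>-1$. In both cases $e^{\beta s}\Pi\varphi$ is bounded in $L^2_sL^2$. Thus $\int\theta^{2\gamma-1}\|\phi\|^2dt\le C$, and \eqref{heat} gives the rest of the norm.
\end{proof}

\begin{lem}\label{lem1}
Assume \eqref{param} and let $\gamma\in I$. Suppose that $L\phi=F\in Y_\gamma$ with $\phi=\phi_0$ at $\theta=T'$, where $\phi_0=0$ if $T'>1$. Then $\Lambda(\phi_0,F)=\lim_{\theta\to0}\langle\phi,\Gamma\rangle$ exists, and
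\begin{equation}\label{Lam}
\Bigl|\Lambda-\langle\phi_0,\Gamma(1)\rangle-\int_0^1\langle F,\Gamma\rangle\,d\theta\Bigr|\le C\Bigl(\xi^{1/2}\|\phi_0\|+\|F\|_{Y_{11/8}(\theta<1)}+\|F\|_{Y_\gamma(\theta>1)}\Bigr).
\end{equation}
If $\Lambda=0$, then $\|\phi\|_{X_\gamma}\le C(\|\phi_0\|+\|F\|_{Y_\gamma})$. The constants are independent of $\mu,\xi,T',\gamma$.
\end{lem}

\begin{proof}
We have $\|\phi\nabla V\|+\|U\nabla G_\xi\phi\|+\xi\|UG_\xi\phi\|\le C\theta^{-1/2}\|\phi\|$. Hence
\begin{equation}\label{en}
\frac d{dt}\|\phi\|^2+\|\nabla\phi\|^2+\mu\|\phi\|^2\le C_1\theta^{-1}\|\phi\|^2+C\|F\|^2_{-1,\theta}.
\end{equation}
Suppose that $T'>1$. The term $\mu\|\phi\|^2$ absorbs $C_1\theta^{-1}\|\phi\|^2$ for $\theta\ge4C_1$, and Gronwall's lemma applies for $1\le\theta\le4C_1$. This gives $\|\phi\|_{X_\gamma(\theta>1)}\le C\|F\|_{Y_\gamma(\theta>1)}$, which also controls the value of $\phi$ at $\theta=1$.

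Now let $\theta\le1$. The Fourier transform gives
$$\|\nabla(G_\xi-G_0)\phi\|_\infty+\xi\|G_\xi\phi\|_\infty\le C\xi^{1/2}\|\phi\|.$$
Since $\|U\|=C\theta^{-1/4}$, we obtain $\|(L-L_*)\phi\|_{-1,\theta}\le C\xi^{1/2}\theta^{-1/4}\|\phi\|$. Therefore
\begin{equation}\label{gain}
\|(L-L_*)\phi\|_{Y_{\gamma'-1/4}}\le C\xi^{1/2}\|\phi\|_{X_{\gamma'}}\quad\hbox{for all }\gamma'>\tfrac14 .
\end{equation}

By \eqref{en}, $\phi$ is controlled in $X_{\gamma'}$ for some large $\gamma'\in\frac{11}8+\frac14\mathbb N$. Applying Lemma~\ref{lem0} and \eqref{gain} repeatedly to $L_*\phi=F-(L-L_*)\phi$, we lower the index in steps of $1/4$ and reach
$$\|\phi\|_{X_{11/8}}\le C\bigl(\|\phi|_{\theta=1}\|+\|F\|_{Y_{11/8}}\bigr).$$
Then $L_*\phi\in Y_{9/8}$, so $\Lambda$ exists, and \eqref{Lam} follows from \eqref{cons} and \eqref{gain}. If $\Lambda=0$, Lemma~\ref{lem0} lets us continue through the indices $\frac98,\frac78,\frac58,\frac38$ and finally $\gamma$, because $\gamma>\frac18$.
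\end{proof}

\subsection{The effect of a boundary bump}

\begin{lem}\label{bump}
Let $h=\ell h_*(x'/\ell)$ with $0<\ell<1$. There is a constant $c_*\ne0$ such that
$$\Lambda(0,F_h)=c_*\ell^2+O(\ell^{9/4}),\qquad\|F_h\|_{Y_\gamma}\le C\ell^{2\gamma-1/2},$$
uniformly under \eqref{param} and for $\gamma\in I$.
\end{lem}

\begin{proof}
The function $q$ is $O(\ell)$ and is supported in $\{\ell\le|x'|\le2\ell\}$. The trace inequality $\|\zeta\|_{L^4(\R^2)}\le C\|\nabla\zeta\|$ gives
\begin{equation}\label{psih}
\|qS^{-2}\db\|_{-1,\theta}\le\frac{C\ell^{5/2}}{(\ell^2+\theta)^2},\qquad\|\nabla\psi_h\|+\xi\|\psi_h\|\le\frac{C\ell^{5/2}}{\ell^2+\theta}.
\end{equation}
For $\theta\le\ell^2$, scaling and elliptic regularity also give $\|\nabla\psi_h\|_{L^6}+\xi\|\psi_h\|_{L^6}\le C\ell^{-1/2}$. We use $\|U\|_{L^3}\le C\theta^{-1/2}$ in that range and $U\le C/\theta$ for $\theta\ge\ell^2$. This yields
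$$\|F_h\|_{-1,\theta}\le C\ell^{5/2}\,\theta^{-1/2}(\ell^2+\theta)^{-3/2}.$$
Integrating, we obtain the stated bound in $Y_\gamma$, as well as
\begin{equation}\label{Fh}
\|F_h\|_{Y_{11/8}(\theta<1)}\le C\ell^{9/4},\qquad\|F_h\|_{Y_\gamma(\theta>1)}\le C\ell^{5/2}.
\end{equation}

Next, by the first identity in \eqref{gauss} and the equation for $\psi_h$,
$$\int U\nabla\psi_h\cdot\nabla\Gamma=16\int_{\R^2}\frac{q\Gamma}{S^2}\,dx'-4\xi^2\int\frac{\psi_h\Gamma}S .$$
Therefore
$$\langle F_h,\Gamma\rangle=8\int_{\R^2}\frac{q\Gamma}{S^2}\,dx'+\int\Bigl(\mu U-\frac{4\xi^2}S\Bigr)\psi_h\Gamma .$$
By \eqref{psih}, the last integral is at most $C\theta^{-1}\|\psi_h\|_{L^6}\|\Gamma\|_{L^{6/5}}\le C\ell^{5/2}\theta^{-1/4}$. On $\{x_3=0\}$, scaling gives
$$\int_0^\infty\frac{8\Gamma}{S^2}\,d\theta=\frac{c_1}{|x'|},\qquad c_1=\int_0^\infty\frac{8\,\theta^{1/2}e^{-1/4\theta}}{(1+2\theta)^2}\,d\theta\in(0,\infty),$$
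and the range $\theta>1$ contributes $O(1)$ to this integral. Since $\int|q|\,dx'\le C\ell^3$, we get
$$\int_0^1\langle F_h,\Gamma\rangle\,d\theta=c_1\int_{\R^2}\frac q{|x'|}\,dx'+O(\ell^{5/2}).$$
Finally, viewing $h$ and $h_*$ as functions of the radius $\tau$, we have
$$\int_{\R^2}\frac q{|x'|}\,dx'=2\pi\int_0^\infty(\tau h'-h)\,d\tau=-4\pi\ell^2\int_0^\infty h_*\,d\tau\ne0 .$$
The lemma now follows from \eqref{Lam} and \eqref{Fh}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{model}]
By Lemma~\ref{bump}, we can fix $\ell$ so that $|\Lambda(0,F_h)|\ge|c_*|\ell^2/2$ for $h=\ell h_*(x'/\ell)$. By \eqref{Lam}, we can fix $\xi_*<1$ so that $\Lambda(\chi_1,0)\ge\frac12\langle\chi_1,\Gamma(1)\rangle>0$ whenever $\xi\le\xi_*$ and $T'=1$. Let $F$ now denote the rescaled $k$-th component of the data. By \eqref{Lam}, $|\Lambda(0,F)|\le C\|F\|_{Y_\gamma}$.

If $\xi_k\sqrt T\le\xi_*$, we use no bump and take the initial value $A_k\chi_1$, where
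$$A_k=-\Lambda(0,F)/\Lambda(\chi_1,0).$$
Otherwise we take zero initial value and the bump $a_k\ell h_*(x'/\ell)$, where
$$a_k=-\Lambda(0,F)/\Lambda(0,F_h).$$
In both cases the resulting solution has $\Lambda=0$. So Lemma~\ref{lem1} bounds it in $X_\gamma$ by $C\|F\|_{Y_\gamma}$.

We scale back and sum over $k$ by orthogonality. Returning to the original data $F$, this gives $\|\phi\|_{X_\gamma}\le C\|F\|_{Y_\gamma}$ and a function $h$ of the form \eqref{formh}. Since $\xi_k\ell_k\le1$,
$$\|h\|_\gamma^2\le C\sum_ka_k^2\,\ell_k^{4\gamma-1}\le C\|F\|_{Y_\gamma}^2,$$
and $h$ is supported in $\{|x'|\le2\sqrt T\}$. The function $A=\sum A_kY_k$ is a finite sum, hence smooth. The construction is independent of $\gamma$ and depends on $k$ only through $\mu_k$, so it commutes with rotations.
\end{proof}

\section{Appendix. Proof of Lemma~\ref{moser}}

We adapt the Moser iteration of \cite{AS} to mixed norms. Let $k>\|F_0\|_{\mathcal M}+\|F_1\|_{\mathcal M}$, and set
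$$\tilde w=w_++k,\qquad\mathcal W=1+|W_0|+|W_1|+k^{-1}(|F_0|+|F_1|),\qquad\|y\|_{\mathcal V}^2=\sup_t\|y\|^2+\iint|\nabla y|^2 .$$
Let $\zeta\in[0,1]$ be a cutoff which vanishes near the parabolic boundary of $P_1$, except on $\{x_3=-a\}$. The usual test functions (with truncated powers) give, for $j\ge1$,
\begin{equation}\label{cacc}
\|\zeta\tilde w^j\|_{\mathcal V}^2\le Cj^2\iint\bigl(\mathcal W^2\zeta^2+|\nabla\zeta|^2+|\zeta_t|\bigr)\tilde w^{2j}.
\end{equation}

For $y=\zeta\tilde w^j$ and fixed $(z,t)$, we have $\|y\|_{L^3_x}^2\le C\|y\|_{L^2_x}\|\nabla y\|_{L^2_x}$. Define $s'\in(2,\infty)$ by $\frac1{s'}=\frac12-\frac2s$. H\"older's inequality and interpolation in time give
$$\iint\mathcal W^2y^2\le C\|\mathcal W\|_{\mathcal M}^2\,\|y\|_{L^{s'}_tL^2}\|\nabla y\|_{L^2_tL^2}\le C\|y\|_{\mathcal V}^{2-2/s'}\|y\|_{L^2_tL^2}^{2/s'}.$$
By Young's inequality, \eqref{cacc} becomes
$$\|\zeta\tilde w^j\|_{\mathcal V}^2\le Cj^{2s'}\iint\bigl(\zeta^2+|\nabla\zeta|^2+|\zeta_t|\bigr)\tilde w^{2j}.$$
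The left side controls the norm of $\zeta\tilde w^j$ in $L^{2(1+2/n)}$. Iterating over $j=(1+2/n)^i$ on cylinders shrinking to $P_{1/2}$ gives $\|\tilde w\|_{L^\infty(P_{1/2})}\le C\|\tilde w\|_{L^2(P_1)}$. The same argument applies to $-w$. \qed

\end{document}
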